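# Gapped ground states that are stable against large perturbations are invertible

Claude

*Autonomous unpublished manuscript*

**Abstract.** A state of a quantum spin system is invertible if it can be disentangled locally once a suitable second state is stacked on it. Invertible states are expected to be exactly the gapped ground states without topological excitations, and invertibility has served as a hypothesis for showing that boundaries and impurities hardly affect the bulk. We prove the opposite implication in every spatial dimension. Suppose that no boundary condition imposed at distance $\exp(r^\beta)$, $\beta<1$, allows a state of low energy to differ substantially from the gapped ground state on a cube of radius $r$. If this holds for one large $r$, the ground state is invertible, and its inverse consists of finite-dimensional spins. No frustration-freeness, local gap, area law or translation invariance is assumed, and every invertible state arises in this way. For translation invariant frustration-free Hamiltonians with a local gap, a qualitative hypothesis suffices: the absence of positive-energy superselection sectors implies invertibility.

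## 1 Informal statement of the result

Precise definitions are given in Section 2. Consider a spin system on $\mathbb Z^d$ with a Hamiltonian $H=\sum_X h_X$ whose terms decay rapidly in $\operatorname{diam}X$, and a ground state $\mu$. Perturb $H$ by an operator $J$ of arbitrary size, acting outside a cube of radius $R$. We assume two properties.

1. The state $\mu$ is gapped.
2. For every such $J$, each state whose energy is within $\delta$ of the ground state energy of $H+J$ resembles $\mu$ on the concentric cube of radius $r$. Resemblance is meant weakly: the reduced density matrices differ in trace norm by at most $1$, which is half the maximal value.

The second property says that no boundary condition makes it cheap to place something recognizable in the middle of the sample.

**Informal claim on invertibility:** *Fix $\delta>0$ and $\beta<1$. If these properties hold for one sufficiently large $r$, with $R\le\exp(r^\beta)$, then there is a state $\mu'$ of a second spin system such that $\mu\otimes\mu'$ is obtained from a product state by a local Hamiltonian evolution of finite duration.*

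Conversely, every invertible state has a Hamiltonian with both properties and $R=O(r)$. Stability against large perturbations therefore characterizes invertible states.

For translation invariant $H$, property 2 holds with some finite $R$ as soon as $H$ has no superselection sectors of positive energy. For frustration-free Hamiltonians with a local gap, we show that this qualitative condition already implies invertibility. As an example, a translation invariant frustration-free commuting projector model that has only one ground state on $\mathbb Z^d$ has an invertible ground state.

### 1.1 Discussion

#### 1.1.1 Invertibility and topological excitations

Invertibility was proposed by Kitaev [2] as a definition of short-range entanglement. Earlier work mostly derives consequences from it. Bachmann, De Roeck, Donvil and Fraas [1] proved stability against large perturbations from invertibility, frustration-freeness, a local gap and local topological quantum order (LTQO). Related results cover weakly interacting spins [3] and power-law interactions [4]. The toric code shows that invertibility cannot simply be dropped from [1], but, as noted in [4], this does not show that it is necessary. In two dimensions, trivial and invertible states are known to have no anyons [5, 6].

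We know of two general results in the direction of this paper. Gapped ground states of finite-range spin chains are short-range entangled [7]; see also [8]. Translation invariant commuting Pauli Hamiltonians with a nondegenerate ground state are disentangled by a quantum cellular automaton [9]. The first result relies on the geometry of the line and the second on polynomial algebra. Our theorems need neither. They make the consequences of invertibility available from a spectral hypothesis, for instance the area law in any dimension, which follows through the bound on entanglement rates in [10].

#### 1.1.2 Role of the energy window

It is not enough to require property 2 for exact ground states. Give the stabilizers of the toric code couplings in $(1,2)$ that increase strictly with the first coordinate. Stabilizers inside the cube commute with $H+J$. If one of them is violated away from the boundary, moving the anyon one step to the left lowers the energy. Hence every ground state of $H+J$ equals $\mu$ on the cube of radius $R-O(1)$, although $\mu$ is not invertible. So the literal converse of the theorem in [1] is false, and $\delta>0$ is needed.

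#### 1.1.3 Method and related ideas

We first turn property 2 into an operator inequality for the energy density. By duality, this yields a local channel that extracts energy at a rate proportional to the energy present. Repeating the channel prepares $\mu$ approximately. The last step, Theorem 4, shows that one good approximate preparation of a gapped ground state forces exact invertibility.

Several ingredients come from elsewhere.

- Exact preparation of a pure state by local channels implies invertibility [11]; see also [12] for preparation with ancillas. Theorem 4 is a robust version of this observation.
- Convex duality for local energy extraction appears in [13].
- The filtered energy density is due to Hastings and Kitaev [14, 15].
- Appendix A adapts the stability argument of [16–18] and the isoperimetric argument of [1].
- The parent Hamiltonian and the swap argument in Section 5 are folklore for invertible states, and the channel used there is essentially the stitching map of [1].
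- Testing a condition at a single scale is in the spirit of Dobrushin and Shlosman [19].

#### 1.1.4 Remaining assumptions

For a general frustrated Hamiltonian, we do not prove that the absence of sectors alone implies invertibility. We prove that a translation invariant gapped counterexample would need $R>\exp(r^\beta)$ for every $\beta<1$ and all large $r$.

Our sectors are defined by Borchers' condition of positive energy [20], which also counts extended defects such as infinite flux lines. We make no claim about the cone criterion of [5, 6], and we do not treat fermions.

## 2 Setup

### 2.1 Preliminaries

#### 2.1.1 Spatial structure

We use the sup-distance on $\mathbb Z^d$. We write $B_r(x)$ for the cube of radius $r$ around $x$, $B_r=B_r(0)$, and $(X)_r$ for the set of sites within distance $r$ of $X$.

A *spin system* assigns to each site a Hilbert space of finite, uniformly bounded dimension. Its quasi-local algebra is $\mathcal A$, the subalgebra of a region $X$ is $\mathcal A_X$, and $\mathbb E_X:\mathcal A\to\mathcal A_X$ is the normalized partial trace. For states we set
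$$|\rho-\sigma|_X=\sup\{|\rho(A)-\sigma(A)|:A\in\mathcal A_X,\ \|A\|\le1\}.$$
A *channel on* a finite set $X$ is a map $\Phi(A)=\sum_iK_i^*AK_i$ with $K_i\in\mathcal A_X$ and $\sum_iK_i^*K_i=1$. It turns $\rho$ into $\rho\circ\Phi$. Representations are left implicit when operators act on vectors. General background is in [21].

#### 2.1.2 Locality

As in [1], $\mathcal M$ is the class of positive non-increasing functions $m$ with $\sup_re^{r^\theta}m(r)<\infty$ for every $\theta<1$. An operator $A$ is *$m$-localized at $x$* if
$$\|A\|\le m(0),\qquad \|A-\mathbb E_{B_r(x)}A\|\le m(r)\quad(r\ge0).$$
It is *localized* if this holds for some $x$ and some $m\in\mathcal M$. A *local family* $(A_x)$ consists of operators $A_x$ that are $m$-localized at $x$ with a common $m\in\mathcal M$.

An *interaction* is a collection of self-adjoint $h_X\in\mathcal A_X$ such that, for some $m_h\in\mathcal M$,
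$$\sup_x\sum_{X\ni x}\frac{\|h_X\|}{m_h(\operatorname{diam}X)}\le1 .$$
It defines the local family $h_x=\sum_{X\ni x}h_X/|X|$. Conversely, a self-adjoint local family defines an interaction by telescoping in $r$.

A *locally generated automorphism* (LGA) is the time-one evolution under a piecewise continuous time-dependent interaction, with a decay function independent of time. LGAs form a group. An LGA has *range* $\ell$ if it and its inverse map each $\mathcal A_X$ into $\mathcal A_{(X)_\ell}$.

### 2.2 Hamiltonian and boundary conditions

Fix a spin system with on-site dimensions between $2$ and $D$, and an interaction $h$. Write $H=\sum_Xh_X$ formally, $H_\Lambda=\sum_{X\subset\Lambda}h_X$, and $\tau_t$ for the dynamics. A state $\mu$ is a *ground state* if $\mu(A^*[H,A])\ge0$ for all local $A$. The change of energy caused by a channel is the operator
$$\Delta(\Phi)=\sum_X\big(\Phi(h_X)-h_X\big)\in\mathcal A .$$

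An operator $G$ is *admissible for $B_R(x)$* if
$$G=H_\Lambda+J-\min\operatorname{spec}(H_\Lambda+J)$$
for some finite $\Lambda\supset B_R(x)$ and some self-adjoint $J\in\mathcal A_{\Lambda\setminus B_R(x)}$. There is no bound on $J$. Such a $G$ is also admissible for every smaller cube inside $B_R(x)$.

### 2.3 Assumptions

**Assumption 1 (Gap).** *$\mu$ is a ground state of $H$. Its GNS vector $\Omega$ and GNS Hamiltonian $H_\mu$ satisfy $H_\mu\ge\gamma(1-|\Omega\rangle\langle\Omega|)$ for some $\gamma>0$.*

Such a state is pure. The next definition quantifies its stability against large perturbations.

**Definition 1 (Healing length).** $R_\delta(r)$ is the smallest integer $R\ge r$ such that, for every site $x$, every $G$ admissible for $B_R(x)$ and every state $\rho$,
$$\rho(G)\le\delta\quad\Longrightarrow\quad|\rho-\mu|_{B_r(x)}\le1 .$$
If there is no such $R$, then $R_\delta(r)=\infty$.

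**Definition 2 (Sectors).** A representation of $\mathcal A$ has *positive energy* if $\tau_t$ is implemented in it by $e^{itH_\pi}$ with a self-adjoint $H_\pi\ge0$. We say that $H$ has *no superselection sectors* if every such representation is a multiple of the GNS representation of $\mu$.

**Definition 3 (Frustration-free parents).** An interaction $g$ is a *frustration-free parent* of $\mu$ if $g_X\ge0$ and $\mu(g_X)=0$ for all $X$. Let $P_r(x)$ project onto the kernel of $\sum_{X\subset B_r(x)}g_X$. The parent has a *local gap* if, for some $C$ and some $0<\kappa<1$,
$$1-P_r(x)\le Ce^{r^\kappa}\sum_{X\subset B_r(x)}g_X\qquad\text{for all }x,r .$$
It satisfies *LTQO* if there is $m\in\mathcal M$ such that $\rho(P_r(x))=1$ implies $|\rho-\mu|_{B_{r/2}(x)}\le m(r)$.

These are weaker forms of Assumptions 1–3 in [1].

#### 2.3.1 Invertibility

**Definition 4.** A state $\mu$ is *invertible* if there are a spin system $\mathcal A'$, a state $\mu'$ on it, and an LGA $\alpha$ of $\mathcal A\otimes\mathcal A'$ such that $(\mu\otimes\mu')\circ\alpha$ is a pure product state.

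This is the infinite-volume form of Assumption 4 in [1], with the same decay class.

### 2.4 Results

**Theorem 1.** *Let Assumption 1 hold, and fix $\delta>0$ and $0<\beta<1$. There is $r_0$, depending only on $d,D,m_h,\gamma,\delta,\beta$, with the following property. If $R_\delta(r)\le\exp(r^\beta)$ for at least one $r\ge r_0$, then $\mu$ is invertible.*

**Theorem 2.** *Let $H$ and $\mu$ be translation invariant, let Assumption 1 hold, and suppose that $H$ has no superselection sectors.*

1. *$R_\delta(r)<\infty$ for all $r$ and all $\delta<\gamma/4$.*
2. *Suppose that $\mu$ has a translation invariant frustration-free parent $g$ with a local gap, and that either $g=h$ or $g$ satisfies LTQO. Then $\mu$ is invertible.*

**Theorem 3.** *Every invertible state $\mu$ has a Hamiltonian $H$ that satisfies Assumption 1, has no superselection sectors, and has $R_\delta(r)=O(r)$ for some $\delta>0$. Any frustration-free parent of $\mu$ with a local gap and LTQO is such a Hamiltonian.*

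**Corollary.**

1. *A state is invertible if and only if it is a gapped ground state of a Hamiltonian with $R_\delta(r)=O(r)$ for some $\delta>0$.*
2. *Let Assumption 1 hold, and let $h$ be a translation invariant frustration-free parent of $\mu$ with a local gap and LTQO. Then $\mu$ is invertible if and only if $H$ has no superselection sectors.*
3. *Let $h$ be a translation invariant, finite-range interaction of commuting projectors with a common zero-energy state $\mu$. If $\mu$ is the only ground state on $\mathbb Z^d$, then it is invertible.*

Items 1 and 2 follow by combining the theorems; in item 2, LTQO makes $\mu$ the only zero-energy state, so it is translation invariant. Item 3 is proved in Section 4.4. Theorems 1 and 2 rest on the following result, which needs only the gap.

**Theorem 4.** *Let Assumption 1 hold. There is $\ell_0$, depending only on $d,D,m_h,\gamma$, with the following property. Let $\ell\ge\ell_0$ be an integer and $L=\ell^{d+1}$. Suppose that there are a spin system $\mathcal A'$, a pure product state $\omega_0$ on $\mathcal A\otimes\mathcal A'$ and an LGA $\mathcal C$ of range $\ell$, such that the restriction of $\sigma=\omega_0\circ\mathcal C$ to $\mathcal A$ satisfies*
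$$\sup_x|\sigma-\mu|_{B_{3L}(x)}\le L^{-2d-4}.\tag{1}$$
*Then $\mu$ is invertible, with an inverse on $\mathcal A'$.*

In particular, if no ancillas are used, $\mu$ itself is the image of a product state under an LGA.

## 3 Proof of Theorems 1 and 4

Constants $C,c>0$ and functions $m\in\mathcal M$ may change from line to line. They never depend on sites, on $J$, or on the scales $r,R,\ell$.

We use standard locality facts, collected in Appendix B. A *filter* is a function $f$ with $|f(t)|\le m(|t|)$. We write
$$A_f=\int f(t)\tau_t(A)\,dt,\qquad\hat f(E)=\int f(t)e^{itE}\,dt .$$
There are real filters $w,W$ such that, for localized $A$,
$$A=A_w+i[H,A_W],\qquad A_w\Omega=\mu(A)\Omega .\tag{2}$$
The operators $\tilde h_x=(h_x)_w-\mu(h_x)$ form a self-adjoint local family, and
$$\tilde h_x\Omega=0,\qquad[H,A]=\sum_x[\tilde h_x,A].\tag{3}$$
They need not be positive.

### 3.1 A bound on the energy density

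Put $b=5(d+3)^3$. We say that the *cooling bound holds at scale $R$* if
$$\tilde h_x\le R\,G+R^{-b}\qquad\text{for all $x$ and all $G$ admissible for }B_R(x).\tag{4}$$

**Proposition 1.** *If $r$ is large and $R_\delta(r)\le\exp(r^\beta)$, then the cooling bound holds at scale $R=\lceil\exp(r^\beta)\rceil$.*

*Proof.* Fix $\beta<\beta'<\theta<\theta'<1$ and set $T=r^\theta$. Let $G$ be admissible for $B_R(x)$, and define
$$Z=e^T\int_{-T}^T\tau_t(\tilde h_x^2)\,dt,\qquad\Pi=(1+Z)^{-1}.$$
Since $Z\Omega=0$, we have $\mu(\Pi)=1$. By (B2) and the resolvent identity, the local operator $(1+\mathbb E_{B_r(x)}Z)^{-1}$ is within $C\varepsilon_r$ of $\Pi$, where $\varepsilon_r=e^{CT-r^{\theta'}}$. For large $r$, this error is at most $1/8$.

The local operator lies between $0$ and $1$. By Definition 1, a state with $\rho(G)\le\delta$ therefore has $\rho(\Pi)\ge1-\frac12-\frac28=\frac14$. Hence
$$G':=G+4\delta\,\Pi\ \ge\ \delta .\tag{5}$$

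Next, $\Pi Z\Pi\le1$ gives $\int_{-T}^T\|\tau_t(\tilde h_x)\Pi\xi\|^2dt\le e^{-T}$ for unit vectors $\xi$. The function $t\mapsto\|\tau_t(\tilde h_x)\Pi\xi\|$ has Lipschitz constant at most $C$, so its supremum on $[-T,T]$ is at most $Ce^{-T/3}$. Using (B2) again,
$$\|\tilde h_xe^{isG}\Pi\|\le C(e^{-T/3}+\varepsilon_r),\qquad|s|\le T .$$

Choose a filter with $\hat f=1$ on $[0,\delta/2]$ and $\hat f=0$ on $[\delta,\infty)$. Then $\hat f(G')=0$ by (5), and Duhamel's formula gives
$$\hat f(G)=-4i\delta\int dt\,f(t)\int_0^tds\;e^{isG}\,\Pi\,e^{i(t-s)G'} .$$
Multiplying on the left by $\tilde h_x$, we obtain
$$\|\tilde h_x\hat f(G)\|\le C(e^{-T/3}+\varepsilon_r)+C\int_{|t|>T}|tf(t)|\,dt\le Ce^{-r^{\beta'}} .$$
Let $P$ be the spectral projection of $G$ for $[0,\delta/2]$. Since $\hat f(G)P=P$ and $1-P\le2G/\delta$,
$$\tilde h_x\le\|\tilde h_x\|(1-P)+2\|\tilde h_xP\|\le CG+Ce^{-r^{\beta'}} .$$
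This implies (4) for large $r$. ∎

### 3.2 Cooling one block

Boundary conditions are the Lagrange multipliers for the problem of extracting energy from a block. This converts (4) into a channel.

**Lemma 1.** *If the cooling bound holds at scale $R$, then for each $x$ there is a channel $\Phi_x$ on $B_R(x)$ with*
$$R\,\Delta(\Phi_x)\le-\tilde h_x+R^{-b}.\tag{6}$$

*Proof.* Write $B=B_R(x)$. The function $(\Phi,\rho)\mapsto\rho(R\Delta(\Phi)+\tilde h_x)$ is affine and continuous in each variable, on compact convex sets. By the minimax theorem, it suffices to show for each state $\rho$ that
$$\rho(\tilde h_x)\le RE_*+R^{-b},\qquad E_*:=\max_{\Phi\text{ on }B}\big(-\rho(\Delta(\Phi))\big).$$

Given $\epsilon>0$, choose a finite $\Lambda_0\supset B$ such that $\|\tilde h_x-\mathbb E_{\Lambda_0}\tilde h_x\|\le\epsilon$, and such that the terms $h_X$ that meet both $B$ and $\Lambda_0^c$ have total norm at most $\epsilon$. Choose $\Lambda\supset\Lambda_0$ so large that $\rho|_{\Lambda_0}$ extends to a pure state $\psi$ on $\mathcal A_\Lambda$.

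Let $\sigma$ be a state on $\mathcal A_\Lambda$ that agrees with $\psi$ on $\Lambda\setminus B$. Purifications of this common marginal are related by an isometry, so $\sigma=\psi\circ\Phi$ for a channel $\Phi$ on $B$. Hence $\sigma(H_\Lambda)\ge\psi(H_\Lambda)-E_*-4\epsilon$.

Now express the constraint on $\sigma$ as a supremum over self-adjoint $J\in\mathcal A_{\Lambda\setminus B}$. A second use of the minimax theorem gives
$$\min_{\sigma=\psi\text{ on }\Lambda\setminus B}\sigma(H_\Lambda)=\sup_J\big(\min\operatorname{spec}(H_\Lambda+J)-\psi(J)\big).$$
So some admissible $G$ has $\psi(G)\le E_*+5\epsilon$. Evaluating (4) in any extension of $\psi$ to $\mathcal A$ yields
$$\rho(\tilde h_x)-2\epsilon\le R(E_*+5\epsilon)+R^{-b}.$$
Let $\epsilon\to0$. ∎

### 3.3 A cooling circuit

**Proposition 2.** *If the cooling bound holds at a sufficiently large scale $R$, then the hypothesis of Theorem 4 holds with $\ell=8R^{d+3}$.*

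*Proof.* **The circuit.** In one *round*, each site tosses a coin that shows heads with probability $p=|B_{4R}|^{-1}$. A site $x$ is *active* if its coin is the only one in $B_{4R}(x)$ that shows heads. This has probability $p'\ge p/e$. We apply $\Phi_x$ at all active sites. Their blocks are more than $2R$ apart.

To make a round unitary, add at each site a coin qubit and a register for a Stinespring unitary $u_x$ of $\Phi_x$. Let $c_x$ be the projection, diagonal in the coins, onto the event that $x$ is active. The operators $c_x\log u_x$ commute: for $x\ne y$, either $c_xc_y=0$ or $u_x,u_y$ have disjoint supports. They generate an LGA of range $8R$.

Let $\mathcal C$ consist of $n=R^{d+2}$ rounds, each with fresh ancillas, acting on any pure product state of the physical spins. It has range $\ell$. It remains to prove (1) at a given site $z$.

**Reduction to finite energy.** Set $Y_j=B_{3L+\ell+2Rj}(z)$. Let $\rho_0$ be obtained from $\mu$ by resetting the spins in $Y_0$ to the initial product state. Obtain $\rho_j$ from $\rho_{j-1}$ by one round in which only the active sites in $Y_j$ are used. An observable in $B_{3L}(z)$, evolved backwards through all rounds, stays inside $Y_0$. Therefore $\rho_n=\sigma$ on $B_{3L}(z)$.

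Each $\rho_j$ is obtained from $\mu$ by a channel on $(Y_j)_R$, so it is a density matrix in the GNS space of $\mu$. By (3), its expectation of $H_\mu$ is
$$E_j=\sum_x\rho_j(\tilde h_x),\qquad\text{with }E_0\le C|Y_0| .$$

**Energy gained in one round.** For a set $S$ of active sites, $\Delta(\prod_{x\in S}\Phi_x)$ differs from $\sum_{x\in S}\Delta(\Phi_x)$ only through terms $h_X$ that meet at least two blocks. These have diameter larger than $2R$, so the difference has norm at most $|Y_j|m(R)$. Averaging over the coins and using (6),
$$E_j-E_{j-1}\le-\frac{p'}R\sum_{x\in Y_j}\rho_{j-1}(\tilde h_x)+|Y_j|\big(R^{-b-1}+m(R)\big).$$
The state $\rho_{j-1}$ equals $\mu$ outside $(Y_{j-1})_R$, and $\mu(\tilde h_x)=0$. Hence $\sum_{x\notin Y_j}|\rho_{j-1}(\tilde h_x)|\le|Y_j|m(R)$. For large $R$ we conclude that
$$E_j\le(1-cR^{-d-1})E_{j-1}+|Y_n|R^{-b}.$$
Since $|Y_n|\le CL^d$, iteration gives
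$$E_n\le CL^d\big(e^{-cR}+R^{d+1-b}\big).$$

By the gap, $\|\rho_n-\mu\|\le2\sqrt{E_n/\gamma}$. Now $L=CR^{(d+1)(d+3)}$ and $b-d-1>(d+1)(d+3)(5d+8)$. So this norm is at most $L^{-2d-4}$ for large $R$. ∎

### 3.4 Tests for the ground state

We next construct an operator that annihilates $\Omega$ exactly and that certifies two things: a cube is in the state $\mu$, and it is uncorrelated with any auxiliary system.

**Lemma 2.** *Let $\ell$ be large and $L=\ell^{d+1}$. For each $x$ there is $Z_x\ge0$ in $\mathcal A$ with $Z_x\Omega=0$ and the following properties.*

1. *$\|Z_x-\mathbb E_{B_s(x)}Z_x\|\le m(s)$ for $s\ge2L$.*
2. *If $\varphi$ is a state on $\mathcal A\otimes\mathcal A'$ with $\varphi(Z_x)\le1$, then*
$$\big|\varphi(T)-\varphi\big((\mu\otimes\mathrm{id})(T)\big)\big|\le e^{-\ell}\|T\|\qquad\text{for all }T\in\mathcal A_{B_\ell(x)}\otimes\mathcal A'.$$

*Proof.* Let $O_1,\dots,O_N$ be a basis of $\mathcal A_{B_\ell(x)}$ made of unitaries that are orthonormal for the normalized trace. Here $N\le e^{C\ell^d}$. Every $T$ as above equals $\sum_kO_k\otimes T_k$ with $\|T_k\|\le\|T\|$.

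Put $A_k=(O_k)_w-\mu(O_k)$, so that $A_k\Omega=0$. By (2) and (3),
$$O_k-\mu(O_k)=A_k+i\sum_y[\tilde h_y,(O_k)_W].$$
The terms with $|y-x|>L$ have total norm at most $m(L)$. Define
$$Z_x=M\Big(\sum_kA_k^*A_k+\sum_{y\in B_L(x)}\tilde h_y^2\Big),\qquad M=N^2L^{2d}e^{4\ell}.$$

If $\varphi(Z_x)\le1$, then $\varphi(A_k^*A_k)\le1/M$, and $\varphi(\tilde h_y^2)\le1/M$ for $y\in B_L(x)$. The $T_k$ commute with $\mathcal A$. By the Cauchy–Schwarz inequality, the left side in item 2 is thus at most
$$N\big(CL^dM^{-1/2}+m(L)\big)\|T\| .$$
This is at most $e^{-\ell}\|T\|$ for large $\ell$, because $\log N\le CL^{d/(d+1)}$.

For $s\ge2L$, each operator $A_k^*A_k$ or $\tilde h_y^2$ in the sum is within $m(s)$ of $\mathcal A_{B_s(x)}$. The factor $M(N+|B_L|)\le\exp(Cs^{d/(d+1)})$ can be absorbed in $m$. This proves item 1. ∎

### 3.5 From approximate to exact preparation

*Proof of Theorem 4.* We construct a Hamiltonian that does not couple $\mathcal A$ to $\mathcal A'$, but whose only ground state is related to $\omega_0$ by an LGA.

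Let $n_x$ project onto the orthogonal complement of the vector of $\omega_0$ at $x$, and set
$$p_x=\mathcal C^{-1}(n_x),\qquad p_x'=(\mu\otimes\mathrm{id})(p_x)\in\mathcal A'.$$
Both operators are supported in $B_\ell(x)$ and lie between $0$ and $1$. The $p_x$ are commuting projections with $\sigma(p_x)=0$.

Partition $\mathbb Z^d$ into blocks $\Lambda_z=Lz+\{0,\dots,L-1\}^d$. With $F(u)=u/(1+u)$, define
$$S_z=\sum_{x\in\Lambda_z}Z_x,\qquad S_z'=L\sum_{x\in\Lambda_z}p_x',\qquad k_z=F(S_z)+F(S_z'),$$
and $\bar p_z=1-\prod_{x\in\Lambda_z}(1-p_x)$. By Lemma 2 and the resolvent identity, $F(S_z)$ is within $L^dm(s)$ of an operator between $0$ and $1$ supported in $(\Lambda_z)_s$, for every $s\ge2L$.

In any representation, let $\Pi,\Pi'$ be the spectral projections of $S_z,S_z'$ for $[0,1]$. They commute, and
$$1-\Pi\le2F(S_z),\qquad1-\Pi'\le2F(S_z').$$

**Step 1: $\bar p_z\le4k_z+4/L$.** Let $\varphi$ be a vector state from the range of $\Pi\Pi'$. Then $\varphi(Z_x)\le1$ for all $x\in\Lambda_z$, so Lemma 2 gives
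$$\varphi(\bar p_z)\le\sum_{x\in\Lambda_z}\big(\varphi(p_x')+e^{-\ell}\big)\le2/L .$$
For a general unit vector $\xi$, it follows that
$$\|\bar p_z\xi\|^2\le2\|\bar p_z\Pi\Pi'\xi\|^2+2\|(1-\Pi\Pi')\xi\|^2\le4/L+4\langle\xi,k_z\xi\rangle .$$

**Step 2: $\sigma(k_z)\le5/L$.** Since $\mu(F(S_z))=0$, hypothesis (1) gives
$$\sigma(F(S_z))\le\tfrac12L^{-2d-4}+2L^dm(2L)\le L^{-2d-4}.$$
Apply $\Pi$ to the GNS vector of $\sigma$ and normalize. The resulting state is within $3L^{-d-2}$ of $\sigma$ in norm, and Lemma 2 applies to it for every $x\in\Lambda_z$. Therefore
$$\sigma(p_x')=\sigma(p_x'-p_x)\le e^{-\ell}+3L^{-d-2}\le4L^{-d-2}.$$
This gives $\sigma(F(S'_z))\le\sigma(S_z')\le4/L$.

**Step 3: $\sum_z\mathcal C(k_z)$ is a small perturbation of a trivial model.** Regard each block as one site $z$, and measure distances in this coarse lattice. Then $\bar n_z=\mathcal C(\bar p_z)$ projects onto the complement of the vector of $\omega_0$ at $z$. Let $\nu_z$ project onto the complement of the vector of $\omega_0$ on $B_3(z)$, and put
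$$\hat k_z=\mathbb E_{B_3(z)}\mathcal C(k_z),\qquad a_z=\nu_z\big(4\hat k_z+8/L\big)\nu_z,\qquad v_z=4\,\mathcal C(k_z)-a_z .$$
We have $\|\hat k_z-\mathcal C(k_z)\|\le1/L$. Step 1 and $\bar n_z\le\nu_z$ then give
$$\bar n_z\le a_z\le9,\qquad\omega_0(a_z)=0 .$$
Step 2 gives $\|\hat k_z(1-\nu_z)\|^2=\omega_0(\hat k_z^2)\le12/L$, so $\|v_z\|\le CL^{-1/2}$. For integer $s\ge3$,
$$\|v_z-\mathbb E_{B_s(z)}v_z\|\le CL^dm\big((s-1)L\big)\le\frac CL\sup_{u\ge s-1}u^{d+1}m(u).$$
Thus $v_z$ is $L^{-1/2}m_1$-localized at $z$, with $m_1\in\mathcal M$ independent of $\ell$.

The threshold in Proposition 3 of Appendix A does not depend on on-site dimensions. For large $\ell$, that proposition shows that $\sum_z(a_z+v_z)=4\sum_z\mathcal C(k_z)$ has exactly one ground state, of the form $\omega_0\circ\alpha$ with $\alpha$ an LGA. An LGA of the coarse lattice is also an LGA of the original lattice.

**Step 4: factorization.** By Step 3, the only ground state of $\sum_zk_z$ is $\omega_0\circ\alpha\circ\mathcal C$. On the other hand,
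$$\sum_zk_z=\sum_zF(S_z)+\sum_zF(S_z'),$$
where the first sum acts on $\mathcal A$ and the second on $\mathcal A'$. The terms of the first sum are nonnegative and annihilate $\Omega$, so $\mu$ is a ground state for it. Let $\mu'$ be any ground state of the second sum. The GNS Hamiltonians add, so $\mu\otimes\mu'$ is a ground state of $\sum_zk_z$. By uniqueness,
$$\mu\otimes\mu'=\omega_0\circ\alpha\circ\mathcal C .$$
Hence $\mu$ is invertible. ∎

*Proof of Theorem 1.* Combine Propositions 1 and 2 with Theorem 4. ∎

## 4 Proof of Theorem 2

### 4.1 Limits of boundary conditions

We work in the universal representation of $\mathcal A$, in which every state is a vector state. Let $G_n$ be admissible for cubes around the origin whose radii tend to infinity. By (B2), $e^{itG_n}Ae^{-itG_n}\to\tau_t(A)$ in norm for each $A\in\mathcal A$, uniformly for bounded $t$.

Call a bounded sequence of vectors $(\xi_n)$ *regular* if
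$$\lim_{s\to0}\ \limsup_n\ \sup_{|t|\le s}\|e^{itG_n}\xi_n-\xi_n\|=0 .$$
Regular sequences form a vector space, invariant under $\mathcal A$ and under $e^{itG_n}$. Define an inner product by taking $\lim_n\langle\xi_n,\xi_n'\rangle$ along a fixed free ultrafilter. Dividing out null vectors and completing gives a Hilbert space $\mathcal K$ that carries a representation of $\mathcal A$.

The maps $[\xi_n]\mapsto[e^{itG_n}\xi_n]$ form a strongly continuous unitary group $e^{itH_\pi}$ that implements $\tau_t$. Regularity allows us to approximate time integrals by Riemann sums uniformly for large $n$. Hence, for every filter,
$$\hat f(H_\pi)[\xi_n]=[\hat f(G_n)\xi_n].\tag{7}$$
Since $G_n\ge0$, taking $\hat f$ supported in $(-\infty,0)$ shows that $H_\pi\ge0$. So $\mathcal K$ has positive energy.

We will also use the elementary bound
$$\|e^{itG}\psi-\psi\|^2\le2|t|\langle\psi,G\psi\rangle\qquad(G\ge0).\tag{8}$$

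### 4.2 Finiteness of the healing length

Suppose that $R_\delta(r)=\infty$. By translation invariance, there are $G_n$ as above and unit vectors $\psi_n$ with $\langle\psi_n,G_n\psi_n\rangle\le\delta$, whose states are at distance greater than $1$ from $\mu$ on $B_r$. By (8), $(\psi_n)$ is regular. Let $\psi$ be its class in $\mathcal K$. The state of $\psi$ is at distance at least $1$ from $\mu$.

By hypothesis, $\mathcal K$ is the tensor product of the GNS space of $\mu$ with a multiplicity space $\mathcal K'$. The unitaries $e^{-itH_\mu}e^{itH_\pi}$ commute with $\mathcal A$. Hence $H_\pi=H_\mu\otimes1+1\otimes H'$, and $H'\ge0$ because $0\in\operatorname{spec}H_\mu$.

By (7) and Markov's inequality, $\psi$ has spectral weight at least $1-\delta/\gamma$ in $[0,\gamma)$. That spectral subspace lies in $\Omega\otimes\mathcal K'$. So the state of $\psi$ is within $2\sqrt{\delta/\gamma}<1$ of $\mu$, a contradiction. This proves item 1.

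### 4.3 The cooling bound from the absence of sectors

For item 2, it suffices by Proposition 2 and Theorem 4 to prove (4) for all large $R$.

**A left ideal.** Write $P_r=P_r(0)$ and $P_{-1}=1$. Let $\mathcal N$ be the set of localized $A$ such that $\|AP_r\|\le m(r)$ for some $m\in\mathcal M$ depending on $A$. This is a left ideal in the algebra of localized operators, and its elements annihilate $\Omega$. We claim that, for $A\in\mathcal N$ and every $\theta<1$,
$$\|\tau_t(A)P_r\|\le Ce^{C|t|-r^\theta},\tag{9}$$
with $C$ depending on $A$ and $\theta$.

If $g=h$, use (B2) to replace $\tau_t$ by the evolution under $H_{B_r}$, and note that $e^{-itH_{B_r}}P_r=P_r$. If $g$ satisfies LTQO, then for any $A'$ with $A'\Omega=0$,
$$\|A'P_r\|\le2\|A'-\mathbb E_{B_{r/2}}A'\|+\|A'\|\,m(r)^{1/2}.\tag{10}$$
Apply this to $A'=\tau_t(A)$ and use (B2). This proves (9), which implies that $\mathcal N$ is invariant under $\tau_t$ and under filters.

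Clearly $g_0\in\mathcal N$. Also $\tilde h_0\in\mathcal N$: by (9) if $g=h$, and by (10) in the other case. Put
$$q_y=\big(g_y+|\tilde h_y|\big)^{1/2}.$$
Then $q_0\in\mathcal N$. Indeed, for positive $A,A'$ we have $\|A^{1/2}-A'^{1/2}\|\le\|A-A'\|^{1/2}$ and $\|A^{1/2}P_r\|^2\le\|AP_r\|$.

The projections $P_r$ decrease. Telescoping and the local gap give, for $A\in\mathcal N$ and any vector $\psi$,
$$\|A\psi\|\le\sum_{r\ge0}\|AP_{r-1}\|\,\|(1-P_r)\psi\|,\qquad\|(1-P_r)\psi\|^2\le Ce^{r^\kappa}\sum_{y\in B_r}\langle\psi,g_y\psi\rangle .\tag{11}$$
In particular, if $\|q_y\psi\|\le(1+|y|)^b$ for all $y$, then
$$\|A\psi\|\le\|A\|_{\mathcal N}:=C\sum_{r\ge0}e^{r^\kappa}\|AP_{r-1}\|<\infty .\tag{12}$$

**Rescaling a violation.** Suppose that (4) fails along a sequence $R_n\to\infty$. We may take $x=0$. There are then unit vectors $\psi_n$ with
$$\|q_0\psi_n\|^2>R_n\langle\psi_n,G_n\psi_n\rangle+R_n^{-b}.$$
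Let $y_n$ maximize $(1+|y|)^{-b}\|q_y\psi_n\|$. Comparison with $y=0$ shows that $|y_n|\le C\sqrt{R_n}$. Translate $y_n$ to the origin and divide $\psi_n$ by $\|q_{y_n}\psi_n\|$. For large $n$, $G_n$ is now admissible for $B_{R_n/2}$, and
$$\|q_0\psi_n\|=1,\quad\|q_y\psi_n\|\le(1+|y|)^b,\quad\|\psi_n\|\le R_n^{b/2},\quad\langle\psi_n,G_n\psi_n\rangle\le R_n^{-1}.$$

The vectors $\psi_n$ may be unbounded, but $\|A\psi_n\|\le\|A\|_{\mathcal N}$ for $A\in\mathcal N$ by (12). By (8) and (B2),
$$\|e^{itG_n}A\psi_n-\tau_t(A)\psi_n\|\le C\sqrt{|t|/R_n}+CR_n^{b/2}\min\big(1,e^{C|t|-(R_n/2)^\theta}\big).$$
The right side tends to zero uniformly for bounded $t$, and also after integration against a filter. Moreover, $\|\tau_t(A)-A\|_{\mathcal N}\to0$ as $t\to0$, by (9) and dominated convergence.

So $(A\psi_n)$ is regular. Its class $\eta(A)\in\mathcal K$ satisfies
$$\|\eta(A)\|\le\|A\|_{\mathcal N},\qquad e^{itH_\pi}\eta(A)=\eta(\tau_t(A)),\qquad\hat f(H_\pi)\eta(A)=\eta(A_f).$$
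The closure $\mathcal K_0$ of $\eta(\mathcal N)$ is therefore a representation of positive energy. It is nonzero because $\|\eta(q_0)\|=1$. By hypothesis, it contains a unit vector $\xi$ whose state is $\mu$.

**The contradiction.** Let $A\in\mathcal N$. Choose a filter with $0\le\hat f\le1$, $\hat f=1$ on $[0,E]$, and $\hat f=0$ on $(-\infty,-\gamma/2]$. Put $A'=A_f\in\mathcal N$. By the gap,
$$A'^*\Omega=\hat f(-H_\mu)A^*\Omega=\mu(A^*)\Omega=0 .$$
Hence the localized operator $\Pi_M=(1+MA'A'^*)^{-1}$ fixes $\Omega$, and so it fixes $\xi$. Furthermore,
$$\|\Pi_MA'P_r\|\le\min\big(M^{-1/2},\|A'P_r\|\big),$$
so $\|\Pi_MA'\|_{\mathcal N}\to0$ as $M\to\infty$. Since $\langle\xi,\eta(A')\rangle=\langle\xi,\eta(\Pi_MA')\rangle$ for all $M$, this inner product vanishes.

As $E\to\infty$, we have $\eta(A')=\hat f(H_\pi)\eta(A)\to\eta(A)$. Thus $\xi$ is orthogonal to $\mathcal K_0$, which is absurd. This completes the proof of Theorem 2. ∎

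### 4.4 Commuting projectors

We prove item 3 of the Corollary. Being the only ground state, $\mu$ is pure and translation invariant. The interaction $h$ is a frustration-free parent with a local gap. Every local $A$ is a finite sum of local operators $A_k$ with $[H,A_k]=kA_k$, $k\in\mathbb Z$.

It follows that $H_\mu$ has integer spectrum. Each unit vector in its kernel defines a ground state, hence the state $\mu$, and by irreducibility it is a multiple of $\Omega$. So Assumption 1 holds with $\gamma=1$.

In a nonzero representation of positive energy, take a unit vector $\xi$ with spectral support within $1/2$ of the bottom of the spectrum. The vectors $A_k\xi$ are mutually orthogonal, and they vanish for $k<0$. Thus $\langle\xi,A^*[H,A]\xi\rangle\ge0$, so the state of $\xi$ is $\mu$. The existence of such a vector is the only consequence of Definition 2 that Section 4.3 uses. ∎

## 5 Proof of Theorem 3

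Here constants may depend on the data in Definitions 3 and 4. Let $(\mu\otimes\mu')\circ\alpha=\omega_0$, let $n_x$ be as in Section 3.5, and put
$$p_x=\alpha(n_x),\qquad u_x=(\mathrm{id}\otimes\mu')(p_x),\qquad u_x'=(\mu\otimes\mathrm{id})(p_x).$$
These are nonnegative local families with zero expectation in $\mu\otimes\mu'$.

**Comparison of number operators.** Consider the state $\mu\otimes\mu'\otimes\mu\otimes\mu'$, with factors numbered $1$ to $4$. It is disentangled by applying $\alpha$ to the pairs $14$ and $32$. Lemma 3 of Appendix A, applied in that frame, gives
$$p_x^{12}\le\sum_ym(|x-y|)\big(p_y^{14}+p_y^{32}\big).$$
Taking the expectation in factors $3$ and $4$, we obtain
$$p_x\le\sum_ym(|x-y|)(u_y+u_y').\tag{13}$$

For the first assertion of the theorem, take $H=\sum_xu_x$ and write $h_x=u_x$. For the second, take $h=g$. In that case (10), (11) with $A=u_x^{1/2}$, and the Cauchy–Schwarz inequality give $u_x\le\sum_ym(|x-y|)h_y$.

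In both cases, (13) shows that $k_x=\alpha^{-1}(h_x+u_x')$ satisfies the hypotheses of Lemma 4 of Appendix A. Evaluating $\sum_x(h_x+u_x')\ge c\sum_xp_x$ on vectors $A\Omega\otimes\Omega'$, where $\Omega'$ is the GNS vector of $\mu'$, gives Assumption 1.

**Resetting a cube.** Given a state $\rho$, let $\varphi=(\rho\otimes\mu')\circ\alpha$. Let $\varphi_j$ be $\varphi$ with $B_j(z)$ reset to $\omega_0$, and let $V$ be the column of Kraus operators of this reset. Since $u_x'\ge0$,
$$\varphi(k_x)=\rho(h_x),\qquad\varphi_j(k_x)\ge(\rho\otimes\mu')\big(\alpha(V)^*h_x\alpha(V)\big).$$
Restrict the generator of $\alpha$ to $B_{2j}(z)$. By (B1), this replaces $\alpha(V)$ by an isometry $V'$ supported in $B_{2j}(z)$, with $\|\alpha(V)-V'\|\le m(j)$. For $|x-z|>3j$, the commutators of $h_x$ with both isometries are bounded by $m(|x-z|)$.

The map $\Phi(A)=(\mathrm{id}\otimes\mu')(V'^*AV')$ is a channel of the physical system on $B_{2j}(z)$, and the preceding bounds give
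$$\sum_x\big(\varphi(k_x)-\varphi_j(k_x)\big)\le-\rho(\Delta(\Phi))+m(j).\tag{14}$$

**Healing length.** Let $G$ be admissible for $B_R(z)$ with $R\ge3j$, and let $\rho(G)\le\delta$. Then $\Phi$ fixes $J$ and $\Phi(G)\ge0$, so the right side of (14) is at most $\delta+m(j)$. For $R=2\cdot3^{d+2}r$, Lemma 4 gives
$$\sum_{y\in B_{2r}(z)}\varphi(n_y)\le C(\delta+1/r).$$
Therefore $|\rho-\mu|_{B_r(z)}\le C\sqrt{\delta+1/r}+m(r)$. This is at most $1$ for small $\delta$ and large $r$.

**Sectors.** Let $\rho$ come from a unit vector with spectral support in $[0,E]$, in a representation of positive energy. Then $-\rho(\Delta(\Phi))\le E$ for every local channel. By (14) and Lemma 4 with $r\to\infty$, we get $\sum_y\varphi(n_y)<\infty$.

So $\varphi$ is the norm limit of the states that equal $\varphi$ on $B_j$ and $\omega_0$ outside. It is thus normal with respect to $\omega_0$, and $\rho$ is normal with respect to $\mu$. Vectors of bounded spectral support are dense and $\mu$ is pure. Hence the representation is a multiple of the GNS representation of $\mu$. ∎

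## A Appendix: Perturbations of a product state

Let $\omega_0$ be a pure product state with GNS vector $\Omega_0$, and let $n_x$ be as in Section 3.5. No constant in this appendix depends on the on-site dimensions.

**Lemma 3.** *Let $A=A^*$ be $m$-localized at $x$ with $A\Omega_0=0$. Then $A=\sum_{s\ge0}A^{(s)}$, with self-adjoint $A^{(s)}\in\mathcal A_{B_s(x)}$ such that*
$$\pm A^{(s)}\le6\,m(s-1)\sum_{y\in B_s(x)}n_y ,$$
*where $m(-1)=m(0)$. Also $\|A^{(s)}\|\le6\,m(s-1)$ and $A^{(s)}\Omega_0=0$.*

*Proof.* Let $\nu_s=1-\prod_{y\in B_s(x)}(1-n_y)$, and put $A_s=\nu_s(\mathbb E_{B_s(x)}A)\nu_s$ and $A_{-1}=0$. We have
$$\|(\mathbb E_{B_s(x)}A)(1-\nu_s)\|=\|(\mathbb E_{B_s(x)}A)\Omega_0\|\le m(s),$$
so $\|A-A_s\|\le3m(s)$. Take $A^{(s)}=A_s-A_{s-1}$. Then $A^{(s)}=\nu_sA^{(s)}\nu_s$, and $\nu_s\le\sum_{y\in B_s(x)}n_y$. ∎

**Lemma 4.** *Let $(k_x)$ be a self-adjoint local family with $k_x\Omega_0=0$. Suppose that $\sum_xk_x\ge c\sum_xn_x$ as forms on the vectors $A\Omega_0$ with $A$ local. For a state $\varphi$, let $\varphi_j$ be $\varphi$ with $B_j(z)$ reset to $\omega_0$. If $E\ge0$ and*
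$$\sum_x\big(\varphi(k_x)-\varphi_j(k_x)\big)\le E\qquad\text{for }r\le j\le3^{d+1}r,$$
*then $\sum_{y\in B_r(z)}\varphi(n_y)\le C(E+1/r)$.*

*Proof.* Write $N_j=\sum_{y\in B_j(z)}\varphi(n_y)$. Decompose each $k_x$ by Lemma 3. Sort the terms according to whether their cube lies inside $B_j(z)$, lies outside it, or crosses its boundary.

Let $\varphi^j$ equal $\varphi$ on $B_j(z)$ and $\omega_0$ outside. A crossing cube that contains $y$ has radius at least $\frac12\big||y-z|-j\big|$. So in each of the states $\varphi,\varphi_j,\varphi^j$, the crossing terms contribute at most
$$X_j=\sum_ym\big(\big||y-z|-j\big|\big)\varphi(n_y)$$
in absolute value.

The form inequality, evaluated in $\varphi^j$, shows that the inside terms have expectation at least $cN_j-X_j$ in $\varphi$. They vanish in $\varphi_j$. The outside terms have the same expectation in $\varphi$ and $\varphi_j$. Hence $cN_j\le E+3X_j$.

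Averaging over $u\le j<2u$ gives
$$cN_u\le E+\frac CuN_{3u}+m(u)\qquad\text{for }u=r,3r,\dots,3^dr .$$
Combine these $d+1$ inequalities with $N_{3^{d+1}r}\le Cr^d$. ∎

**Proposition 3.** *Let $a_x\in\mathcal A_{B_3(x)}$ satisfy $n_x\le a_x\le9$ and $\omega_0(a_x)=0$. Let $v_x$ be self-adjoint and $\epsilon m_1$-localized at $x$, with $m_1\in\mathcal M$. If $\epsilon\le\epsilon_0(d,m_1)$, then $K=\sum_x(a_x+v_x)$ has exactly one ground state, and it equals $\omega_0\circ\alpha$ for an LGA $\alpha$.*

*Proof.* **Finitely many perturbing terms.** In the GNS space of $\omega_0$ we have
$$K_0:=\sum_xa_x\ \ge\ N:=\sum_xn_x\ \ge\ 1-|\Omega_0\rangle\langle\Omega_0| .$$
For finite $\Lambda$, put $V=\sum_{x\in\Lambda}v_x$ and $K_s=K_0+sV$. Take the filters $w,W$ for the gap $1/2$, and let subscripts refer to the dynamics of $K_s$. Solve $\partial_sU_s=-iV_WU_s$ with $U_0=1$. The first identity in (2) gives $\partial_s(U_s^*K_sU_s)=U_s^*V_wU_s$. Thus
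$$U_s^*K_sU_s=K_0+\sum_{x\in\Lambda}y_x(s),\qquad y_x(s)=\int_0^sU_u^*(v_x)_wU_u\,du .\tag{15}$$
By Appendix B, $y_x(s)$ is $\epsilon m$-localized at $x$, uniformly in $\Lambda$, in $s\le1$ and in $\epsilon\le1$.

Suppose that $K_u$ has a simple ground state with gap at least $1/2$ for all $u\le s$. That ground state is an eigenvector of each $(v_x)_w$. So the derivative of $U_u^*K_uU_u$ commutes with its ground state projection, and first-order perturbation theory shows that this projection is constant. It is therefore $|\Omega_0\rangle\langle\Omega_0|$.

Consequently, $y_x^\circ(s)=y_x(s)-\omega_0(y_x(s))$ annihilates $\Omega_0$. Lemma 3 gives
$$K_0+\sum_{x\in\Lambda}y_x^\circ(s)\ge(1-C\epsilon)N\ge\tfrac34N\tag{16}$$
for small $\epsilon$. So $K_s$ has gap at least $3/4$. Since $V$ is bounded, continuity in $s$ extends the conclusion up to $s=1$.

**The limit $\Lambda\uparrow\mathbb Z^d$.** By Appendix B, the dynamics converge. Hence so do the filtered operators $(v_x)_w$ and $(v_x)_W$, the automorphisms $A\mapsto U_s^*AU_s$, and the operators $y_x^\circ(1)$. The localization bounds are uniform throughout.

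Call the limits $\alpha$ (at $s=1$) and $y_x^\circ$. Then $\alpha$ is an LGA, and (15) becomes
$$\alpha([K,A])=[\hat K,\alpha(A)],\qquad\hat K=\sum_x(a_x+y_x^\circ),$$
for localized $A$. So $\alpha$ identifies the ground states of $K$ and $\hat K$. The terms of $\hat K$ annihilate $\Omega_0$, and (16) persists in the limit. In particular, $\omega_0$ is a ground state of $\hat K$.

No local channel lowers the energy of a ground state. Thus any ground state $\varphi$ of $\hat K$ satisfies the hypothesis of Lemma 4 with $E=0$, for all $r$. This gives $\varphi(n_y)=0$ for all $y$, that is, $\varphi=\omega_0$. ∎

## B Appendix: Locality estimates

### B.1 Propagation bounds

For each $\theta<1$, our interactions have finite norm with respect to the $F$-function $e^{-r^\theta}(1+r)^{-d-1}$. Let $O\in\mathcal A_X$ and $G=H_\Lambda+J$, with $\Lambda\supset(X)_r$ and $J$ supported in $\Lambda\setminus(X)_r$. The Lieb–Robinson bound [22, Section 3] and Duhamel's formula give
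$$\|\tau_t(O)-e^{itG}Oe^{-itG}\|\le C|X|\,\|O\|\,e^{C|t|-r^\theta}.\tag{B1}$$
To see this, compare both evolutions with the one under $H_{(X)_r}$. That evolution keeps $O$ inside $(X)_r$, so $J$ drops out.

The constant depends only on $d,\theta,m_h$. In particular it is independent of on-site dimensions, so $O$ may have matrix coefficients. The same bound holds for time-dependent interactions.

Let $A$ be $m$-localized at $x$, and let $G$ be admissible for $B_r(x)$. Truncating $A$ at radius $r/2$ and using (B1) with a larger exponent gives, for every $\theta<1$,
$$\|\tau_t(A)-e^{itG}Ae^{-itG}\|+\|\tau_t(A)-\mathbb E_{B_r(x)}\tau_t(A)\|\le Ce^{C|t|-r^\theta}.\tag{B2}$$

We use the following consequences.

- LGAs and filters preserve localization. The bounds are linear in the operator and depend only on $d$ and the decay functions. For filters, split the time integral at $|t|=r^\theta/(2C)$.
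- For $O\in\mathcal A_X$, the operators $\alpha(O)$ and $O_f$ are within $|X|\,\|O\|\,m(r)$ of $\mathcal A_{(X)_r}$.
- For localized $A$, the sum $\sum_x\|[h_x,\tau_t(A)]\|$ grows at most polynomially in $t$. This justifies the exchange of sum and integral in (3).
- If interactions converge termwise with a common decay function, their evolutions converge in norm on each operator, uniformly for bounded times [22, Theorem 3.8].

### B.2 Filters

For each $\gamma>0$ there is an even filter $w\ge0$ with $\int w=1$, $\hat w\ge0$, and $\hat w(E)=0$ for $|E|\ge\gamma$. It is the infinite product of squared sinc functions in [23, Lemma 2.3]. Put
$$W(t)=-\operatorname{sgn}(t)\int_{|t|}^\infty w(s)\,ds .$$
Integration by parts gives the first identity in (2). The second follows from $A_w\Omega=\hat w(H_\mu)A\Omega$ and the gap.

Finally, convolve the indicator function of an interval with a normalized $\hat w$ of small support. For any compact interval $I$ inside an open interval $I'$, this gives a filter $f$ with $0\le\hat f\le1$, $\hat f=1$ on $I$, and $\hat f=0$ outside $I'$.
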